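\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\nex}{\bar{\Phi}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\codim}{\operatorname{codim}}

\title{Rich Lines, Tangent Spaces, and Polynomial Bounds\\ for Edge-Expansion on the Grassmann}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the quantitative form of the Grassmann expansion theorem of Khot, Minzer, and Safra (FOCS 2018), the structural result behind the 2-2 Games Theorem. It states that a non-expanding set of subspaces must be dense in a ``zoom-in zoom-out'' of bounded order. The best known bound, due to Ellis, Kindler, and Lifshitz (STOC 2023), is quasi-polynomial: a set that retains an $\eta=q^{-d}$ fraction of its edges has density $\eta^{O(d)}$ in a zoom of order $O(d)$.

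We prove a polynomial bound over large prime fields. For every $d$ and every prime $q\ge q_0(d)$, such a set has density $\eta^{15}$ in a zoom of order $40d$, regardless of the dimension of the subspaces or of the ambient space. Both parameters are optimal up to the absolute constants. We also show, in the matrix form of the problem, that quasi-polynomial loss is unavoidable for zooms of order $(2-\varepsilon)d$. This range includes the order given by hypercontractivity, and our improvement comes from a different source. We smooth an arbitrary non-expanding set into one that is ruled by lines, give it tangent spaces by the polynomial method, and read off the zoom from a discrete version of Terracini's lemma. As applications we obtain polynomial soundness for the Grassmann agreement test and dimension-independent polynomial bounds on $q$-eposets over the same fields. Our results give no improvement over a fixed field such as $\F_2$.
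\end{abstract}

\section{Introduction}

The structure of non-expanding sets in higher order random walks has become a central topic in hardness of approximation. The main example is the Grassmann graph, whose vertices are the $k$-dimensional subspaces of $\F_q^n$. Dinur, Khot, Kindler, Minzer, and Safra \cite{DKKMS} conjectured that its non-expanding sets are explained by \emph{zooms}, the families of subspaces that contain a fixed small subspace and lie inside a fixed large one. Khot, Minzer, and Safra (KMS) \cite{KMS} proved this and thereby completed the proof of the 2-2 Games Theorem. Their theorem and its variants have since been used in PCP constructions \cite{MZ}, in property testing \cite{KM}, and in the recently announced proof of the Unique Games Conjecture \cite{OpenAI}.

Gaitonde, Hopkins, Kaufman, Lovett, and Zhang (GHKLZ) \cite{GHKLZ} placed this question in the setting of expanding posets and studied how the answer depends on the architecture of the poset. They gave a tight characterization in terms of the \emph{variance} of a set across links (the $\ell_2$-regime), with a loss that necessarily grows with $k$. As they stress, the applications need dimension-independent bounds on the \emph{maximum} density (the $\ell_\infty$-regime). In that regime there is a quantitative gap between the two basic architectures. On product spaces and expanding hypergraphs, a set that survives constant-rate noise with probability $\eta$ has density $\mathrm{poly}(\eta)$ in a link of size $O(\log(1/\eta))$ \cite{KLLM,BHKL,GLL}. On the Grassmann, the best known density is $\eta^{O(\log_q(1/\eta))}$, due to Ellis, Kindler, and Lifshitz (EKL) \cite{EKL}.

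In this work we close the gap over large prime fields.

\begin{theorem}[Polynomial Grassmann Expansion (informal Theorem~\ref{thm:grassmann})]\label{intro:main}
Let $d\ge1$ and let $q\ge q_0(d)$ be prime. For all $n$ and $k$, any set of $k$-dimensional subspaces of $\F_q^n$ with non-expansion at least $\eta=q^{-d}$ has density at least $\eta^{15}$ in a zoom of order at most $40d$.
\end{theorem}

The set in Theorem~\ref{intro:main} is arbitrary, and $q_0$ does not depend on $n$ or $k$. The statement is non-trivial even for linear sets. In its matrix form, applied to a linear space of matrices, it says that the slice rank of a trilinear form is at most a constant times its analytic rank, which is a theorem of Cohen and Moshkovitz \cite{CM} and Adiprasito, Kazhdan, and Ziegler \cite{AKZ}.

The restriction on the field is a real limitation. We conjecture that the theorem holds over every finite field, but our proof needs the characteristic to be large in terms of $d$. It says nothing new for $q=2$, and we do not estimate $q_0(d)$.

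\subsection{Background}\label{sec:background}

We first recall the objects involved. Let $G_q(n,k)$ be the set of $k$-dimensional subspaces of $\F_q^n$. The \emph{lower walk} moves from $L$ to a random hyperplane of $L$ and then to a random $k$-space containing that hyperplane. The \emph{upper walk} passes through a random $(k+1)$-space instead. Both are lazy versions of the walk on the Grassmann graph, in which $L$ and $L'$ are adjacent when $\dim(L\cap L')=k-1$. The \emph{non-expansion} $\nex(S)$ of a non-empty set $S$ is the probability that one step from a random element of $S$ stays in $S$.

\begin{definition}[Zoom]
Given subspaces $A\le B\le\F_q^n$ with $\dim A\le k\le\dim B$, the zoom $[A,B]$ is the set $\{L\in G_q(n,k): A\le L\le B\}$. Its order is $\dim A+\codim B$.
\end{definition}

In the language of GHKLZ, a zoom is the intersection of a link and a co-link. A zoom of order $d$ has non-expansion about $q^{-d}$, and so does a random set of density $q^{-d}$. The best one can hope to deduce from $\nex(S)\ge q^{-d}$ is therefore density $q^{-O(d)}$ in a zoom of order $O(d)$.

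Following Barak, Kothari, and Steurer (BKS) \cite{BKS}, we mostly work in an affine chart. The \emph{shortcode walk} on matrices adds a random matrix $ab^T$, and its zooms are the cosets of product subspaces $U\otimes V$. See Section~\ref{sec:prelims} for details.

\subsection{Results}

We divide the results into three parts: the characterization of edge-expansion, the incidence theorem behind it, and applications.

\subsubsection{Characterizing Edge Expansion}

Theorem~\ref{intro:main} follows from the same statement for the shortcode walk (Theorem~\ref{thm:shortcode}). The zoom it finds is larger by a constant factor than that of EKL, which has order $d+O(1)$. This increase is necessary.

\begin{proposition}[Small Zooms Do Not Suffice (informal Proposition~\ref{prop:tight})]\label{intro:tight}
Over every finite field there are sets of matrices with non-expansion at least $q^{-d}$ whose density in every zoom of order at most $(2-\varepsilon)d$ is $q^{-\Omega(\varepsilon^2d^2)}$.
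\end{proposition}

Thus the quasi-polynomial bound of EKL is tight at the order they consider. A polynomial bound requires zooms of nearly twice the Fourier level responsible for the non-expansion.

\subsubsection{Rich Lines}

The core of the proof is a statement in incidence geometry. A \emph{rank-one line} is a line of matrices in a direction $ab^T\neq0$. Call it \emph{rich} for $S$ if a constant fraction of its points lie in $S$.

\begin{theorem}[Rich Lines Force Zooms (informal Theorem~\ref{thm:ruled})]\label{intro:ruled}
Let $q$ be a prime that is large in terms of $n$ and $m$, and let $S\subseteq\F_q^{n\times m}$. Suppose an $\Omega(q^{-e})$ fraction of the rank-one lines through an average point of $S$ are rich. Then for some $r\le e$, the set $S$ has density $\Omega(q^{-(e-r)})$ in a zoom of order $2r$.
\end{theorem}

Here is the idea. The gradients of the polynomials of degree $\varepsilon q$ that vanish on $S$ give a ``normal space'' at each point. If these spaces have dimension at most $e$, then $S$ is already dense. Otherwise a typical rich line, in direction $ab^T$, has a non-zero normal vector $X$ with $Xb=0$ and $a^TX=0$. We show that the same $X$ remains normal along the line. Fixing $X$, of rank $r$ say, confines the directions to $\ker X^T\otimes\ker X$. This divides the number of available directions by $q^{2r}$, but we show that it divides the number of rich lines through a point by only $q^{r}$. So $e$ drops by $r$, and we iterate.

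Two further steps lead to Theorem~\ref{intro:main}. A non-expanding set need not have any rich lines, but one step of smoothing creates many (Section~\ref{sec:lines}). Also, Theorem~\ref{intro:ruled} needs $q$ to be large in terms of the dimension. We therefore apply it only in random blocks of size $O(d^2)$. The dense blocks obtained in this way form a non-expanding set themselves, and the EKL theorem assembles them into a single zoom (Section~\ref{sec:lifting}). The quasi-polynomial loss then affects only the fraction of blocks that are dense, and leaves the final density unchanged.

\subsubsection{Applications: Agreement Testing and $q$-eposets}

The Grassmann test is given a linear function on each $k$-space, and checks that two random adjacent spaces agree on their intersection.

\begin{corollary}[Polynomial Soundness (informal Corollary~\ref{cor:agreement})]
For primes $q\ge q_0(d)$, a table that passes the Grassmann test with probability $q^{-d}$ agrees with one global linear function on a $q^{-O(d)}$ fraction of some zoom of order $O(d)$.
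\end{corollary}

The bounds also pass to the expanding subposets of the Grassmann studied in \cite{DDFH,GHKLZ}, if zoom-outs are measured from the top level of the poset.

\begin{corollary}[$q$-eposet Edge-Expansion (informal Corollary~\ref{cor:eposet})]
For primes $q\ge q_0(d)$, a set of faces in a $\gamma$-$q$-eposet with non-expansion $q^{-d}+\gamma$ has density $q^{-15d}$ in an interval of order $40d$.
\end{corollary}

\subsection{Related Work}

\paragraph{Expansion on the Grassmann.} The proof of KMS \cite{KMS} analyzes fourth moments of low-degree functions. EKL \cite{EKL} simplified it through a Bonami-type inequality, which loses a factor $q^{O(d^2)}$ at level $d$. Evra, Kindler, and Lifshitz \cite{EvKL} extended this to higher moments, and Minzer and Zheng \cite{MZ} used their result at constant level, where the loss is harmless. GHKLZ \cite{GHKLZ} obtain linear dependence on the pseudorandomness parameter at the price of a factor $\binom{k}{d}_q$. Recent work also describes Boolean functions that have exactly or almost exactly low degree \cite{FLM,LowDeg}. We know of no earlier dimension-independent bound with an absolute exponent for general sets.

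\paragraph{Global Hypercontractivity.} Polynomial bounds were proved on product spaces by Keevash, Lifshitz, Long, and Minzer \cite{KLLM}. They were extended to simplicial high dimensional expanders by Bafna, Hopkins, Kaufman, and Lovett \cite{BHKL} and by Gur, Lifshitz, and Liu \cite{GLL}. In these settings, weight on level $d$ is explained by links of size $d$ with loss $2^{O(d)}$. Proposition~\ref{intro:tight} shows that the linear algebraic setting behaves differently.

\paragraph{The Polynomial Method.} We use polynomials of degree less than $q$ as in Dvir's work on Kakeya sets \cite{Dvir}; the resulting closure operation was studied by Nie and Wang \cite{NW}. Lemma~\ref{lem:size} adapts the minimal-degree gradient argument from the joints problem \cite{GK,KSS,Quilodran}. The fact that the tangent space of a join is constant along its lines is Terracini's lemma, a classical result in projective geometry (see \cite{Zak}). Lemma~\ref{lem:constant} is a version of it for arbitrary finite sets.

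\section{Preliminaries}\label{sec:prelims}

We write $\F=\F_q$. For matrices we put $\langle X,Y\rangle=\sum X_{ij}Y_{ij}$, so that $\langle X,ab^T\rangle=a^TXb$. The density of $S$ in a set $Z$ is $\mu_Z(S)=|S\cap Z|/|Z|$, and $\mu(S)$ is its density in the whole space. We use the standard bound $\binom nk_q\le4q^{k(n-k)}$.

\subsection{The Shortcode Walk}

For $f:\F^{n\times m}\to\mathbb R$, let
\[
Tf(M)=\E_{a\in\F^n,\,b\in\F^m}\big[f(M+ab^T)\big].
\]
We allow $a$ and $b$ to be zero. If $f=\one_S$, then $\nex(S)=\E[f\cdot Tf]/\E[f]$.

For subspaces $U\le\F^n$ and $V\le\F^m$, let $U\otimes V$ be the span of the matrices $uv^T$ with $u\in U$ and $v\in V$. A \emph{zoom} is a coset of $U\otimes V$. Its \emph{type} is $(\codim U,\codim V)$, and its \emph{order} is the sum of these two numbers. The coset of $M$ is determined by the vectors $Mw$ for $w\in V^\perp$ and $z^TM$ for $z\in U^\perp$. Choosing bases identifies a zoom with a smaller matrix space, and this identification preserves rank-one lines and zooms.

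We use the small-set expansion theorem of EKL, in contrapositive form.

\begin{theorem}[\cite{EKL}]\label{thm:EKL}
There is an absolute constant $C_0$ with the following property. Let $r\ge1$ be an integer and $S\subseteq\F^{n\times m}$. Suppose that $\Pr[M+Y\in S]>q^{-r}$, where $M$ is uniform in $S$ and $Y$ is a uniform matrix of rank one. Then $S$ has density at least $q^{-C_0r^2}$ in some zoom of order at most $r+1$.
\end{theorem}

\subsection{Frames}

We restrict to random blocks by means of the following parametrization.

\begin{definition}[Frame]
An $i$-frame in $\F^{n\times m}$ is a triple $\phi=(M,A,B)\in\F^{n\times m}\times\F^{n\times i}\times\F^{m\times i}$. It defines a map $\phi(X)=M+AXB^T$ on $\F^{i\times i}$. The frame is injective if $A$ and $B$ have rank $i$. We write $\mu_\phi(S)=\Pr_X[\phi(X)\in S]$.
\end{definition}

Frames compose by $(M,A,B)\circ(M',A',B')=(M+AM'B^T,AA',BB')$. If $\phi$ is a uniform $j$-frame and $\iota$ is a fixed injective $i$-frame in $\F^{j\times j}$, then $\phi\circ\iota$ is a uniform $i$-frame. Frames are good samplers.

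\begin{lemma}[Sampling]\label{lem:sampling}
For a uniform $i$-frame $\phi$, the variable $\mu_\phi(S)$ has mean $\mu(S)$ and variance at most $2q^{-i}$.
\end{lemma}

\begin{proof}
Fix a non-trivial character $\chi$ of $\F$ and write $\one_S(M)=\sum_Yc_Y\chi(\langle Y,M\rangle)$. Then $\mu_\phi(S)$ is the part of this sum with $A^TYB=0$. Its mean is $c_0$ and its variance is $\sum_{Y\ne0}|c_Y|^2\Pr[A^TYB=0]$. For $Y\neq0$ we have $\Pr[YB=0]\le q^{-i}$, and when $YB\ne0$ we have $\Pr_A[A^TYB=0]\le q^{-i}$. Parseval's identity completes the proof.
\end{proof}

\section{From Non-Expansion to Rich Lines}\label{sec:lines}

The polynomial method needs lines, and a non-expanding set may have none. For example, a random subset of density $1/q$ in a zoom meets a typical line in about one point. Our first step shows that smoothing removes this obstacle at polynomial cost. It works over any finite field.

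\begin{lemma}[Smoothing Creates Lines]\label{lem:lines}
Let $S\subseteq\F^{n\times m}$ satisfy $\nex(S)\ge\eta$, where $q^{-n}+q^{-m}\le\eta^2/8$, and let
\[
\widetilde S=\{M: T\one_S(M)\ge2^{-10}\eta^6\}.
\]
Then $\widetilde S$ is non-empty, and at least $2^{-13}\eta^8q^{n+m-3}|\widetilde S|$ rank-one lines have $q/2$ or more points in $\widetilde S$.
\end{lemma}

\begin{proof}
Let $f=\one_S$ and $\alpha=\E[f]$. For $b,v\in\F^m$, define
\[
\rho(M;v)=\E_a[f(M+av^T)],\qquad \rho(M;b,v)=\E_{a,a'}[f(M+ab^T+a'v^T)].
\]
These are the conditional expectations of $f$ on the cosets of $\F^n\otimes\spn(v)$ and $\F^n\otimes\spn(b,v)$. Since $M+tab^T=(M+av^T)+a(tb-v)^T$, for all $M,a,b$ and $t\in\F$ we have
\begin{equation}\label{eq:identity}
Tf(M+tab^T)=\E_v\big[\rho(M+tab^T;tb-v)\big]=\E_v\big[\rho(M+av^T;tb-v)\big].
\end{equation}
We will show that the right-hand side is often large.

Call $(M,b,v)$ \emph{heavy} if $\rho(M;b,v)\ge\eta^2/2$, and let $h$ be the indicator of this event. It depends on $M$ only through its coset modulo $\F^n\otimes\spn(b,v)$. By Markov's inequality, $\E[h]\le2\alpha/\eta^2$. By Cauchy--Schwarz, $\E[f(M)\rho(M;b,v)]=\E[(Tf)^2]\ge\eta^2\alpha$, so $\E[h\,f(M)\rho(M;b,v)]\ge\eta^2\alpha/2$.

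Call $(M,a,b,v)$ \emph{good} if $(M,b,v)$ is heavy and both $M$ and $M+av^T$ lie in $S$. By conditional Jensen,
\[
\Pr[\text{good}]=\E[h\,\rho(M;v)^2]\ge\E[h\,\rho(M;b,v)^2]=\E[h\,f(M)\rho(M;b,v)]\ge\eta^2\alpha/2.
\]
Put $\tau=\eta^4/64$. Call $(M,a,b,v,t)$ \emph{bad} if $(M,a,b,v)$ is good but $\rho(M+av^T;tb-v)<\tau$. Substitute $M'=M+av^T$, which does not change $h$, and write $\rho'=\rho(M';tb-v)$. Then
\[
\Pr[\text{bad}]\le\E\big[h\,f(M')\one_{\rho'<\tau}\big]=\E\big[h\,\rho'\one_{\rho'<\tau}\big]\le\tau\E[h]\le\eta^2\alpha/32.
\]

For a triple $(M,a,b)$ with $M\in S$, let $x=\Pr_v[\text{good}]$ and $y=\Pr_{v,t}[\text{bad}]$. The average of $x-4y$ over these triples is at least $3\eta^2/8$. Hence $x-4y\ge\eta^2/8$ for at least an $\eta^2/4$ fraction of them. For such a triple, at least half of the values $t$ satisfy $\Pr_v[\text{bad}]\le2y\le x/2$. For these $t$, equation \eqref{eq:identity} gives
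\[
Tf(M+tab^T)\ge\tau x/2\ge2^{-10}\eta^6.
\]
After discarding the triples with $a=0$ or $b=0$, at least $\eta^2q^{n+m}|S|/8$ remain, and each line arises from at most $q^3$ of them. The lemma follows because $|\widetilde S|\le2^{10}\eta^{-6}|S|$ by Markov's inequality.
\end{proof}

\section{Rich Lines and Zooms}\label{sec:ruled}

We now turn to the structure of sets with many rich lines.

\begin{definition}[Ruled Set]
A non-empty set $S\subseteq\F^{n\times m}$ is $(\theta,e)$-ruled if at least $\theta q^{n+m-3-e}|S|$ rank-one lines have $\theta q$ or more points in $S$.
\end{definition}

\begin{theorem}[Rich Lines Force Zooms]\label{thm:ruled}
For all integers $n,m\ge1$ and $e\ge0$ and all $\theta\in(0,1]$, there are $c>0$ and $q_0$ such that the following holds for every prime $q\ge q_0$. Every $(\theta,e)$-ruled subset of $\F^{n\times m}$ has density at least $cq^{-(e-r)}$ in a zoom of type $(r,r)$, for some $0\le r\le e$.
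\end{theorem}

Throughout the proof, implied constants depend on $n,m,e,\theta$, and $q$ is a sufficiently large prime.

We need two algebraic facts. For a tuple $J=(J_1,\dots,J_s)$ of $n\times m$ matrices, write $J_\lambda=\sum_i\lambda_iJ_i$. Call a pair $(a,b)$ \emph{tangent} for $J$ if $a^TJ_ib=0$ for all $i$. The \emph{contact space} of such a pair is
\[
H_J(a,b)=\{X\in\spn J:\ Xb=0,\ a^TX=0\}.
\]

\begin{claim}[Deforming a Contact Vector]\label{claim:deform}
For all $n,m,s$ there is a finite set $\cG_s$ of integer polynomials in the entries of $J$ such that the following holds for all large primes $q$. Let $J,\dot J\in(\F^{n\times m})^s$, and suppose that every $g\in\cG_s$ vanishing at $J$ has zero derivative at $J$ in the direction $\dot J$. If $(a,b)$ is tangent for $J$ and $J_\lambda\in H_J(a,b)$, then $a^T\dot J_\lambda b=0$.
\end{claim}

\begin{claim}[Counting Contact Vectors]\label{claim:count}
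For all $n,m,s,h,r$, all large primes $q$, and all $J\in(\F^{n\times m})^s$, the union of the $h$-dimensional contact spaces of $J$ contains $O_{n,m,s}(q^{h+r})$ matrices of rank $r$.
\end{claim}

Both claims are proved in Appendix~\ref{app}. We enlarge $\cG_s$ so that it contains the $s\times s$ minors of $J$, viewed as an $s\times nm$ matrix.

\subsection{Normal Spaces}

Let $S$ be $(\theta,e)$-ruled by a set of lines $\cL$. Put $\kappa=n+m-2-e$ and $\theta_1=\theta^2/4$. The number of incidences is at least $\theta q|\cL|\ge\theta^2q^\kappa|S|$. Repeatedly delete any point on fewer than $\theta_1q^\kappa$ remaining lines, and any line with fewer than $\theta_1q$ remaining points. This removes at most half of the incidences. It suffices to prove the theorem for a subset of $S$, so we may assume that $S\neq\emptyset$ and that
\begin{equation}\label{eq:degree}
\text{every point of $S$ is on at least $\theta_1q^\kappa$ lines of $\cL$, and every line of $\cL$ has at least $\theta_1q$ points in $S$.}
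\end{equation}

For $M\in S$, define the \emph{normal space} of degree $\Delta$ by
\[
N_\Delta(M)=\{\nabla P(M):\ \deg P\le\Delta,\ P|_S=0\}\le\F^{n\times m},
\]
and let $s(\Delta)=\max_{M\in S}\dim N_\Delta(M)$. Fix a constant $K\ge2(nm+1)^2$ that exceeds the sum of the degrees of the polynomials in $\cG_s$, for every $s\le nm$. The function $s(\cdot)$ is monotone and takes values in $\{0,\dots,nm\}$. So it agrees at two consecutive numbers among $\theta_1q/(4K^i)$, $0\le i\le nm+1$. This gives $\Delta$ with
\begin{equation}\label{eq:stable}
\Delta=\Omega(q),\qquad K\Delta\le\theta_1q/4,\qquad s:=s(\Delta)=s(K\Delta).
\end{equation}
The number $s$ behaves like the codimension of $S$.

\begin{lemma}\label{lem:size}
We have $\mu(S)=\Omega(q^{-s})$.
\end{lemma}

\begin{proof}
Work over the algebraic closure $\overline\F$. The polynomials of degree at most $\Delta$ over $\overline\F$ that vanish on $S$ are spanned by those over $\F$, so their gradients at $M$ lie in $N_\Delta(M)\otimes\overline\F$. Since $S$ is finite, there are $nm-s$ independent linear forms whose span meets each of these spaces only in $0$.

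Suppose $|S|<\binom{\lfloor\Delta\rfloor+nm-s}{nm-s}$. Then some non-zero polynomial $Q$ in these forms, of degree at most $\Delta$, vanishes on $S$. Take one of minimal degree. Its gradient at $M\in S$ lies both in the span of the forms and in $N_\Delta(M)\otimes\overline\F$, so it is zero. By minimality, all partial derivatives of $Q$ are identically zero. As $\deg Q<q$, this makes $Q$ a non-zero constant, a contradiction. Hence $|S|=\Omega(q^{nm-s})$.
\end{proof}

If $s\le e$, Theorem~\ref{thm:ruled} follows with $r=0$. From now on we assume $s>e$.

\subsection{Contact Spaces are Constant Along Lines}

We next pick out a part of $S$ that plays the role of the smooth locus. Choose $P_1,\dots,P_s$ of degree at most $\Delta$ that vanish on $S$ and have independent gradients at some point of $S$. Let
\[
J(M)=(\nabla P_1(M),\dots,\nabla P_s(M)).
\]
Among the points $M\in S$ where $J(M)$ has rank $s$, choose one for which $\cG'=\{g\in\cG_s:g(J(M))\neq0\}$ is maximal under inclusion. Put
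\[
G=\prod_{g\in\cG'}g\circ J,\qquad S^\circ=\{M\in S:G(M)\ne0\}.
\]
Then $S^\circ$ is non-empty. On $S^\circ$ the tuple $J$ has rank $s$, because $\cG'$ contains an $s\times s$ minor. By maximality, $g\circ J$ vanishes on $S^\circ$ for every $g\in\cG_s\setminus\cG'$. By \eqref{eq:stable},
\begin{equation}\label{eq:span}
N_{K\Delta}(M)=\spn J(M)\qquad\text{for all }M\in S^\circ.
\end{equation}

Let $\cL^\circ$ be the set of lines of $\cL$ that meet $S^\circ$. Since $\deg G\le K\Delta$, each of them has at least $\frac34\theta_1q$ points in $S^\circ$. So although $S^\circ$ may be a tiny part of $S$, it is still ruled by the lines through it.

Let $\ell\in\cL^\circ$ have direction $ab^T$. Each $P_i$ has more than $\Delta$ zeros on $\ell$, so it vanishes identically there. Thus $(a,b)$ is tangent for $J(M)$ at every $M\in\ell$. We write $H(M,\ell)=H_{J(M)}(a,b)$.

\begin{lemma}[Discrete Terracini Lemma]\label{lem:constant}
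For every $\ell\in\cL^\circ$ there is a subspace $H_\ell$ such that $H(M,\ell)=H_\ell$ for all but at most $K\Delta$ points $M\in\ell\cap S^\circ$.
\end{lemma}

\begin{proof}
Let $R=ab^T$ be the direction of $\ell$. We first show that for $M\in\ell\cap S^\circ$ and $\lambda\in\F^s$,
\begin{equation}\label{eq:terracini}
J_\lambda(M)\in H(M,\ell)\quad\Longrightarrow\quad\partial_RJ_\lambda(M)\in\spn J(M).
\end{equation}
Let $Y$ be any matrix orthogonal to $\spn J(M)$. If $g\in\cG_s$ vanishes at $J(M)$, then $g\notin\cG'$. The polynomial $G\cdot(g\circ J)$ therefore vanishes on all of $S$, and it has degree at most $K\Delta$. Its gradient at $M$ is $G(M)\nabla(g\circ J)(M)$, so \eqref{eq:span} gives $\partial_Y(g\circ J)(M)=0$. Hence Claim~\ref{claim:deform} applies with $\dot J=\partial_YJ(M)$. By the symmetry of second derivatives,
\[
0=a^T\big(\partial_YJ_\lambda(M)\big)b=\sum_i\lambda_i\,\partial_R\partial_YP_i(M)=\langle\partial_RJ_\lambda(M),Y\rangle.
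\]
Since $Y$ was arbitrary, \eqref{eq:terracini} follows.

Now parametrize $\ell$ by $M_t=M_0+tR$. The map $\lambda\mapsto(J_\lambda(M_t)b,\ a^TJ_\lambda(M_t))$ is given by a matrix over $\F[t]$ with entries of degree at most $\Delta$. Let $s-h$ be its rank over $\F(t)$, and fix a non-zero minor of that size. By Cramer's rule, there are polynomial kernel vectors $\lambda^1(t),\dots,\lambda^h(t)$ of degree at most $s\Delta$ that specialize to a basis of the kernel wherever the minor is non-zero. Call $t\in\F$ \emph{regular} if $M_t\in S^\circ$ and the minor is non-zero at $t$. At most $K\Delta$ points of $\ell\cap S^\circ$ are excluded, so at least $\theta_1q/2>K\Delta$ values of $t$ are regular. If $h=0$ we take $H_\ell=0$ and are done.

Otherwise, put $X_j(t)=J_{\lambda^j(t)}(M_t)$. For regular $t$, these matrices form a basis of $H(M_t,\ell)$. By the product rule and \eqref{eq:terracini}, the derivative $X_j'(t)$ lies in $\spn J(M_t)$. Differentiating the identities $X_j(t)b=0$ and $a^TX_j(t)=0$ then shows that $X_j'(t)\in H(M_t,\ell)$. Hence, for regular $t$, the derivative of
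\[
\omega(t)=X_1(t)\wedge\dots\wedge X_h(t)
\]
is a multiple of $\omega(t)$.

Let $\omega_1\ne0$ and $\omega_2$ be coordinates of $\omega$. The polynomial $\omega_1\omega_2'-\omega_1'\omega_2$ has degree at most $2s(s+1)\Delta\le K\Delta$ and vanishes at every regular $t$, so it is zero. Thus $\omega_2/\omega_1$ has derivative zero and lies in $\F(t^q)$. Its numerator and denominator have degree less than $q$, so it is constant. The Pl\"ucker coordinates of $H(M_t,\ell)$ are therefore the same, up to scaling, for all regular $t$.
\end{proof}

\subsection{The Induction}

It remains to fix one contact vector and pass to the zoom that it defines.

\begin{proof}[Proof of Theorem~\ref{thm:ruled}]
We use strong induction on $e$, for all $n,m,\theta$ at once, and we may assume $s>e$. Call $(M,\ell)$ a \emph{regular incidence} if $\ell\in\cL^\circ$, $M\in\ell\cap S^\circ$, and $H(M,\ell)=H_\ell$. By Lemma~\ref{lem:constant}, every line of $\cL^\circ$ has at least $\theta_1q/2$ regular incidences, and these account for at least two thirds of its points in $S^\circ$. By \eqref{eq:degree}, there are $\Omega(q^\kappa|S^\circ|)$ regular incidences.

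Few of them have $H_\ell=0$. Indeed, fix $M\in S^\circ$. If $(a,b)$ is tangent and $H_{J(M)}(a,b)=0$, then $(a,b)$ is a common zero of the $s$ quadratic polynomials $a^TJ_i(M)b$ at which their gradients are independent. Choose $s$ coordinates on which the Jacobian is invertible, and fix the others. B\'ezout's inequality leaves at most $2^s$ such zeros. So there are $O(q^{n+m-s})$ such pairs, which give $O(q^{n+m-2-s})=O(q^{\kappa-1})$ directions.

Consequently $\Omega(q^{\kappa-1}|S^\circ|)$ lines have $H_\ell\ne0$. By pigeonhole, there are $h,r\ge1$ and a set $\cL'$ of $\Omega(q^{\kappa-1}|S^\circ|)$ lines for which $H_\ell$ has dimension $h$ and contains $\Omega(q^h)$ matrices of rank $r$. For a matrix $X$ of rank $r$, let
\[
\cL_X=\{\ell\in\cL':X\in H_\ell\},\qquad S_X=\{M:(M,\ell)\text{ is regular for some }\ell\in\cL_X\}.
\]
Applying Claim~\ref{claim:count} to $J(M)$ for each $M\in S^\circ$, we find
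\[
\sum_X|\cL_X|=\Omega(q^{\kappa-1+h}|S^\circ|),\qquad\sum_X|S_X|=O(q^{h+r}|S^\circ|).
\]
So some $X$ has $\cL_X\neq\emptyset$ and $|\cL_X|=\Omega(q^{\kappa-1-r}|S_X|)$.

Every line of $\cL_X$ lies in a coset of $\ker X^T\otimes\ker X$. By averaging, the same inequality holds within some coset $Z$ that meets $S_X$. This coset is a zoom of type $(r,r)$, which we identify with $\F^{(n-r)\times(m-r)}$. Since
\[
\kappa-1-r=(n-r)+(m-r)-3-(e-r),
\]
the set $S_X\cap Z$ is $(\theta',e-r)$-ruled in $Z$ for some constant $\theta'>0$. Each point of $Z$ is on at most $4q^{(n-r)+(m-r)-2}$ rank-one lines of $Z$, so $(\theta')^2q^{r-e}\le4$. This forces $r\le e$. The induction hypothesis now gives a zoom of type $(r+r',r+r')$, with $r'\le e-r$, in which $S$ has density $\Omega(q^{-(e-r-r')})$.
\end{proof}

Together with Lemma~\ref{lem:lines}, this gives the main theorem in bounded dimension.

\begin{corollary}\label{cor:bounded}
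Let $d\ge1$ and $j\ge8d$ be integers, and let $q\ge q_0(j,d)$ be prime. Every $S\subseteq\F^{j\times j}$ with $\nex(S)\ge q^{-d}/2$ has density at least $16q^{-15d}$ in a zoom of type $(8d,8d)$.
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:lines} with $\eta=q^{-d}/2$, the set $\widetilde S$ is $(2^{-21},8d)$-ruled. So it has density $\Omega(q^{-8d})$ in a zoom $Z$ of type $(r,r)$ with $r\le8d$. Then
\[
\E_{a,b}\big[\mu_{Z+ab^T}(S)\big]=\E_{M\in Z}\big[T\one_S(M)\big]\ge2^{-10}\eta^6\mu_Z(\widetilde S)=\Omega(q^{-14d}).
\]
Take the best translate of $Z$, partition it into zooms of type $(8d,8d)$, and take the best part.
\end{proof}

\section{Removing the Dependence on Dimension}\label{sec:lifting}

We now show that it is enough to know Corollary~\ref{cor:bounded} for $j=O(d^2)$.

\begin{theorem}[Polynomial Shortcode Expansion]\label{thm:shortcode}
For every integer $d\ge1$ there is $q_0(d)$ such that the following holds for all primes $q\ge q_0(d)$ and all $n,m$. Every $S\subseteq\F^{n\times m}$ with $\nex(S)\ge q^{-d}$ has density at least $4q^{-15d}$ in a zoom of order at most $40d$.
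\end{theorem}

Fix such a set $S$, and put
\[
\alpha=\mu(S),\quad\beta=q^{-15d},\quad R=40d,\quad I=\lceil C_0R^2\rceil+3R,\quad j=10I,\quad t=j-8d.
\]
We take $q$ large in terms of $d$. For $I\le i\le t$, let $\cD_i$ be the set of $i$-frames $\phi$ with $\mu_\phi(S)\ge8\beta(1+i/t)$, and let $p_i$ be its density among all $i$-frames. We view $\cD_i$ as a subset of $\F^{(n+i)\times(m+i)}$, consisting of the matrices
\[
\begin{pmatrix}M&A\\B^T&C\end{pmatrix}\qquad\text{with }(M,A,B)\in\cD_i\text{ and }C\text{ arbitrary}.
\]

\begin{lemma}[Dense Frames Do Not Expand]\label{lem:frames}
For some $I\le i<t$ we have $\nex(\cD_i)\ge\frac12q^{-36d}$.
\end{lemma}

\begin{proof}
We first bound $p_t$ from below. Let $\phi$ be a uniform $j$-frame and $f_\phi=\one_S\circ\phi$. We have $\phi(X+xy^T)=\phi(X)+(Ax)(By)^T$, and for $x,y\ne0$ the triple $(\phi(X),Ax,By)$ is uniform. The steps with $x=0$ or $y=0$ do not leave $S$. Hence $\E[f_\phi\cdot Tf_\phi]$ has average at least $q^{-d}\alpha$, while $\E[f_\phi]$ has average $\alpha$. So with probability at least $q^{-d}\alpha/2$ we have $\E[f_\phi\cdot Tf_\phi]>\frac12q^{-d}\E[f_\phi]$. In that case Corollary~\ref{cor:bounded} gives a zoom of type $(8d,8d)$ on which $f_\phi$ has mean at least $16\beta$.

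The number of zooms of this type in $\F^{j\times j}$ is $\binom j{8d}_q^2q^{j^2-t^2}\le16q^{32dj-192d^2}$. The image of a uniform injective $t$-frame $\iota$ is a uniform such zoom, and $\phi\circ\iota$ is a uniform $t$-frame. Since $p_I\le\alpha/\beta$ by Markov's inequality,
\begin{equation}\label{eq:pt}
p_t\ge\tfrac1{32}\,\alpha\,q^{192d^2-d-32dj}\ge q^{-32dj}p_I.
\end{equation}

Next we show that for $I\le i<t$, a step of the shortcode walk from a uniform matrix has both ends in $\cD_i$ with probability at least $p_{i+1}/2$. Adding $\binom ax\binom by^T$ takes the frame $\phi=(M,A,B)$ to
\[
\phi'=(M+ab^T,\ A+ay^T,\ B+bx^T).
\]
Fix $x$ and $y$, and let $\psi=(M,[A\,|\,a],[B\,|\,b])$. This is a uniform $(i+1)$-frame. We have $\phi=\psi\circ\iota$ and $\phi'=\psi\circ\iota'$ for the fixed injective frames
\[
\iota=\left(0,\binom{\mathrm{Id}}{0},\binom{\mathrm{Id}}{0}\right),\qquad\iota'=\left(e_{i+1}e_{i+1}^T,\binom{\mathrm{Id}}{y^T},\binom{\mathrm{Id}}{x^T}\right).
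\]
Precomposing $\psi$ with a random invertible frame preserves both its law and $\mu_\psi(S)$. So to bound $\Pr[\psi\in\cD_{i+1},\ \psi\circ\iota\notin\cD_i]$, we may take $\iota$ to be a uniform injective frame. At least half of all $i$-frames in $\F^{(i+1)\times(i+1)}$ are injective. By Lemma~\ref{lem:sampling} and Chebyshev's inequality, this probability is at most
\[
p_{i+1}\cdot4q^{-i}\left(\frac t{8\beta}\right)^2\le\frac{p_{i+1}}4.
\]
The same holds for $\iota'$. Hence $\Pr[\phi,\phi'\in\cD_i]\ge p_{i+1}/2$, as claimed.

In particular all $p_i$ are positive, and $\nex(\cD_i)\ge p_{i+1}/(2p_i)$. Since $32dj=320dI$ and $t-I\ge8.9I$, inequality \eqref{eq:pt} gives an $i$ with $p_{i+1}\ge q^{-36d}p_i$.
\end{proof}

We also need to know that the frames inside a zoom remain good samplers.

\begin{lemma}[Sampling Inside a Zoom]\label{lem:zoomsample}
Suppose $S$ has density at most $4\beta$ in every zoom of order at most $R$. Then for $I\le i\le t$, the set $\cD_i$ has density at most $q^{2R-i}/\beta^2$ in every zoom of order at most $R$.
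\end{lemma}

\begin{proof}
Consider a coset of $\widetilde U\otimes\widetilde V$, where $\widetilde U\le\F^n\oplus\F^i$ and $\widetilde V\le\F^m\oplus\F^i$ have codimensions $u$ and $v$ with $u+v\le R$. Let $U,U'$ be the intersections of $\widetilde U$ with the two summands. Each has codimension at most $u$ in its summand. Define $V,V'$ likewise. By averaging, it suffices to treat a coset of $(U\oplus U')\otimes(V\oplus V')$. In such a coset,
\[
M\in M_0+U\otimes V,\qquad A\in A_0+U\otimes V',\qquad B\in B_0+V\otimes U'
\]
are uniform and independent.

Let $\bar P=A_0^{-1}(U)$ and $\bar Q=B_0^{-1}(V)$. These have codimension at most $u$ and $v$ in $\F^i$. For $X_0\in\F^{i\times i}$, put
\[
P_0=X_0B_0^TV^\perp,\qquad Q_0=X_0^TA_0^TU^\perp.
\]
These spaces have dimension at most $v$ and $u$, and they depend only on the coset of $X_0$ modulo $\bar P\otimes\bar Q$. For each such coset, choose $P\le\bar P$ and $Q\le\bar Q$ of dimension $i-2R$ with
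\[
P\cap(P_0+V'^\perp)=0,\qquad Q\cap(Q_0+U'^\perp)=0,
\]
and subdivide the coset into cosets of $P\otimes Q$. This partitions $\F^{i\times i}$ into cells, independently of $\phi=(M,A,B)$.

Fix a cell $X_0+P\otimes Q$, and condition on $A|_{P_0}$ and $B|_{Q_0}$. For $w\in V^\perp$ and $z\in U^\perp$,
\[
\phi(X_0)w=M_0w+A(X_0B_0^Tw),\qquad\phi(X_0)^Tz=M_0^Tz+B(X_0^TA_0^Tz).
\]
So the conditioning fixes the coset $Z$ of $\phi(X_0)$ modulo $U\otimes V$. The maps $A|_P:P\to U$ and $B|_Q:Q\to V$ are still uniform and independent. Given $A$ and $B$, the point $\phi(X_0)$ is uniform in $Z$. Thus the restriction of $\phi$ to the cell is a uniform $(i-2R)$-frame in $Z$.

Let $\xi$ be the fraction of the cell that $\phi$ maps into $S$. Since $\mu_Z(S)\le4\beta$, Lemma~\ref{lem:sampling} gives $\E[(\xi-4\beta)_+^2]\le2q^{2R-i}$. By convexity the same bound holds for $\mu_\phi(S)$, which is the average of $\xi$ over the cells. Frames in $\cD_i$ have $\mu_\phi(S)\ge8\beta$, so Markov's inequality completes the proof.
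\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:shortcode}]
Take $i$ from Lemma~\ref{lem:frames}. The walk adds the zero matrix with probability at most $2q^{-i}$, and $\frac12q^{-36d}-2q^{-i}>q^{-37d}$. By Theorem~\ref{thm:EKL}, $\cD_i$ has density at least $q^{-C_0R^2}$ in a zoom of order at most $37d+1\le R$. If the theorem failed for $S$, Lemma~\ref{lem:zoomsample} would bound this density by $q^{110d-i}\le q^{-C_0R^2-10d}$, a contradiction.
\end{proof}

\section{The Grassmann and $q$-eposets}

In this section we transfer the result to subspaces, derive the applications, and discuss tightness.

\subsection{Edge-Expansion}

The passage from matrices to subspaces uses the random chart of BKS \cite{BKS}.

\begin{theorem}[Polynomial Grassmann Expansion]\label{thm:grassmann}
Let $d\ge1$ be an integer, $q\ge q_0(d)$ a prime, and $0<k<n$. Suppose $S\subseteq G_q(n,k)$ has non-expansion at least $q^{-d}$ in the Grassmann graph, the lower walk, or the upper walk. Then $S$ has density at least $q^{-15d}$ in a zoom of order at most $40d$.
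\end{theorem}

\begin{proof}
For $g\in GL_n(\F)$ and $M\in\F^{(n-k)\times k}$, let $L_g(M)=g\{(x,Mx):x\in\F^k\}$, and let $S_g=\{M:L_g(M)\in S\}$. For uniform $g$ and any $ab^T\ne0$, the pair $(L_g(M),L_g(M+ab^T))$ is a uniform edge of the Grassmann graph. The shortcode walk stays in place with probability at least $\max(q^{-k},q^{-(n-k)})$, which is at least the holding probability of each of the three walks. Hence $\E_g\E[\one_{S_g}\cdot T\one_{S_g}]\ge q^{-d}\E_g[\mu(S_g)]$. So some non-empty $S_g$ has $\nex(S_g)\ge q^{-d}$.

By Theorem~\ref{thm:shortcode}, $S_g$ has density at least $4q^{-15d}$ in a zoom $Z=M_0+U\otimes V$ of order at most $40d$. The map $L_g$ sends $Z$ injectively into $[A,B]$, where
\[
A=g\{(x,M_0x):x\in V^\perp\},\qquad B=L_g(M_0)+g(0\oplus U).
\]
This zoom has the same order as $Z$, and its size is $\binom{\dim U+\dim V}{\dim V}_q\le4|Z|$.
\end{proof}

We recall the definition of a $q$-eposet from \cite{DDFH,GHKLZ}. A $D$-dimensional \emph{$q$-simplicial complex} $X$ is the downward closure of a weighted family of $D$-dimensional subspaces. The distribution on level $X(k)$ is obtained by sampling a top face and then a uniform $k$-dimensional subspace of it. These distributions define upper and lower walks $W_k^+$ and $W_k^-$ on $X(k)$. The complex is a \emph{$\gamma$-$q$-eposet} if for $0<k<D$,
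\[
\|W_k^+-(1-\delta_k)\mathrm{Id}-\delta_kW_k^-\|\le\gamma,\qquad\delta_k=q\,\frac{q^k-1}{q^{k+1}-1}.
\]

\begin{corollary}[$q$-eposet Edge-Expansion]\label{cor:eposet}
Let $q\ge q_0(d)$ be prime, let $X$ be a $D$-dimensional $\gamma$-$q$-eposet, and let $0<k<D$. Suppose $S\subseteq X(k)$ has non-expansion at least $q^{-d}+\gamma$ under the lower walk. Then there are faces $A\le B$ of $X$ with $\dim A+(D-\dim B)\le40d$ such that $S$ contains at least a $q^{-15d}$ fraction of $[A,B]$.
\end{corollary}

\begin{proof}
By the eposet condition, $S$ has non-expansion at least $q^{-d}$ under the upper walk. An edge of that walk can be sampled by choosing a top face $F$ and then an edge of the upper walk on all $k$-subspaces of $F$. So for some $F$, the members of $S$ inside $F$ have non-expansion at least $q^{-d}$. Apply Theorem~\ref{thm:grassmann} in $F$.
\end{proof}

\subsection{Agreement Testing}

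The reduction from agreement to expansion is also due to BKS \cite{BKS}. We include it to record the parameters.

\begin{corollary}[Polynomial Soundness]\label{cor:agreement}
Let $q\ge q_0(d+1)$ be prime, and let $F$ assign a linear function $F[L]:L\to\F$ to each $L\in G_q(n,k)$. Suppose $F[L]$ and $F[L']$ agree on $L\cap L'$ for at least a $q^{-d}$ fraction of adjacent pairs. Then there are a linear function $g:\F^n\to\F$ and a zoom of order at most $40(d+1)$ such that $F[L]=g|_L$ for at least a $q^{-15(d+1)}$ fraction of the spaces $L$ in the zoom.
\end{corollary}

\begin{proof}
Choose $g$ uniformly and let $S_g=\{L:F[L]=g|_L\}$. Each $L$ lies in $S_g$ with probability $q^{-k}$, and each agreeing pair does so with probability $q^{-k-1}$. So some non-empty $S_g$ has non-expansion at least $q^{-d-1}$. Apply Theorem~\ref{thm:grassmann}.
\end{proof}

\subsection{Tightness}

The density in Theorem~\ref{thm:shortcode} cannot be raised above $q^{-d}$. To see this, take a $d$-dimensional space of $n\times n$ matrices whose non-zero elements are invertible, and let $S$ be its orthogonal complement. Then $S$ has density exactly $q^{-d}$ in every zoom of order less than $n$, and $\nex(S)\ge\mu(S)=q^{-d}$ because $T$ is positive semi-definite.

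We finish by showing that the constant $40$ cannot be replaced by any number below $2$, whatever polynomial density is allowed.

\begin{proposition}\label{prop:tight}
Let $q$ be any prime power, let $d$ be even, let $r<2d$, and put $t=d-\lfloor r/2\rfloor$. For all large even $n$, the set
\[
S=\{M\in\F^{n\times n}:\dim\ker(M-M^T)\ge d\}
\]
has $\nex(S)\ge q^{-d}$, and has density at most $5q^{-\binom t2}$ in every zoom of order at most $r$.
\end{proposition}

\begin{proof}
Write $\omega=M-M^T$. Given $M\in S$, fix a $d$-dimensional subspace $K\le\ker\omega$. With probability $q^{-d}$ we have $b\perp K$. In that case $K\cap a^\perp$ lies in the kernel of $\omega+ab^T-ba^T$. This kernel has dimension at least $d-1$, and its dimension is even because the matrix is alternating. So $M+ab^T\in S$.

Now let $M$ be uniform in a coset of $U\otimes V$ of order at most $r$. The law of $\omega$ is invariant under adding $uv^T-vu^T$ for $u\in U\cap V$ and $v\in U+V$. Put $W=(U+V)^\perp$ and $W'=(U\cap V)^\perp$, so that $\dim W\le\lfloor r/2\rfloor$ and $\dim W'\le r$. For $x\in W'\setminus W$, the law of $\omega x$ is invariant under translation by $U\cap V$. Hence $\ker\omega\cap W'\subseteq W$ except with probability $q^{2r-n}$.

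Fix a complement $E$ of $W$, of dimension $n'$. If $M\in S$ and $\ker\omega\cap W'\subseteq W$, then $\ker\omega$ contains a $t$-dimensional subspace $K\le E$ with $K\cap W'=0$. For a fixed such $K$, view vectors as linear functionals. Then $U\cap V$ restricts onto $K^*$, and $U+V$ restricts onto $E^*$. So the restriction of the form $\omega$ to $K\times E$ is uniform subject to being alternating on $K$, and it vanishes with probability $q^{-t(n'-t)-\binom t2}$. There are at most $4q^{t(n'-t)}$ choices of $K$. The density is therefore at most $4q^{-\binom t2}+q^{2r-n}$.
\end{proof}

\appendix
\section{Contact Spaces and Derivations}\label{app}

In this appendix we prove Claims~\ref{claim:deform} and~\ref{claim:count}. We argue in characteristic zero and then transfer to large primes. Let $\K$ be a field of characteristic zero. We use two standard facts about derivations \cite[Chapter VIII, \S5]{Lang}.
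\begin{enumerate}
\item[(D1)] Every derivation from a subring of $\K$ into $\K$ extends to a derivation of $\K$.
\item[(D2)] Let $\K_0$ be a subfield and $x\in\K^N$. As $\delta$ ranges over the derivations of $\K$ that vanish on $\K_0$, the vectors $\delta x$ form a $\K$-subspace whose dimension is the transcendence degree of $\K_0(x)$ over $\K_0$.
\end{enumerate}
The transfer uses the compactness theorem of first-order logic in the following form. If a set of first-order conditions on a finite tuple has no solution in any field of characteristic zero, then some finite subset of them has no solution in any field of sufficiently large characteristic.

\begin{proof}[Proof of Claim~\ref{claim:deform}]
By compactness, it suffices to prove the statement over $\K$ with the hypothesis assumed for \emph{all} integer polynomials $g$. That hypothesis says that $J\mapsto\dot J$ defines a derivation from the ring generated by the entries of $J$ into $\K$. By (D1), it extends to a derivation $\delta$ of $\K$. Applying $\delta$ to $a^TJ_ib=0$ gives
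\[
(\delta a)^TJ_ib+a^T\dot J_ib+a^TJ_i(\delta b)=0.
\]
Multiply by $\lambda_i$ and sum over $i$. The first and last terms vanish because $J_\lambda b=0$ and $a^TJ_\lambda=0$. This leaves $a^T\dot J_\lambda b=0$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{claim:count}]
We first work over $\K$. Suppose that $(a,b)$ is tangent for $J$, that $\dim H_J(a,b)=h$, and that $X=J_\lambda\in H_J(a,b)$ has rank $r$. We show that the entries of $X$ have transcendence degree at most $h+r$ over $\K_0=\mathbb Q(J)$.

Let $\delta,\delta'$ be derivations vanishing on $\K_0$. Apply $\delta\delta'$ to $a^TJ_ib=0$, multiply by $\lambda_i$, and sum. The terms containing $\delta\delta'a$ or $\delta\delta'b$ vanish, which leaves
\[
(\delta a)^TX(\delta'b)+(\delta'a)^TX(\delta b)=0.
\]
So the pairs $(\delta a,\delta b)$ form a totally isotropic subspace for the symmetric form $((u,v),(u',v'))\mapsto u^TXv'+u'^TXv$. This form has rank $2r$, and its radical is $\{(u,v):X^Tu=0,\ Xv=0\}$. Hence the pairs $(X\delta b,X^T\delta a)$ form a space of dimension at most $r$.

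On the other hand, $\delta X=\sum_i(\delta\lambda_i)J_i$ lies in $\spn J$. Differentiating $Xb=0$ and $X^Ta=0$ gives
\[
\big((\delta X)b,\ (\delta X)^Ta\big)=-\big(X\delta b,\ X^T\delta a\big).
\]
The map $Y\mapsto(Yb,Y^Ta)$ on $\spn J$ has kernel $H_J(a,b)$. So the matrices $\delta X$ form a space of dimension at most $h+r$, and (D2) gives the bound on the transcendence degree.

Thus for every set $I$ of $h+r+1$ matrix positions, there is an integer polynomial $Q$ such that $Q(J,\cdot)$ is not the zero polynomial and $Q(J,X_I)=0$. By compactness, $Q$ can be taken from a fixed finite list, and the same statement holds over $\F_q$ for all large primes $q$.

Now fix $J$ over $\F_q$, and let $\Sigma$ be the set of matrices to be counted. For each $I$, multiply together those polynomials $Q(J,\cdot)$ from the list that are non-zero. The product is a non-zero polynomial in the variables $X_I$ that vanishes on $\Sigma$, and its degree is at most a constant $K_1$. Fix a monomial order. The functions on $\Sigma$ are spanned by the monomials that are not divisible by the leading monomial of any non-zero polynomial vanishing on $\Sigma$. In such a monomial every exponent is less than $q$, and at most $h+r$ exponents are $K_1$ or more. Therefore $|\Sigma|\le(2K_1)^{nm}q^{h+r}$.
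\end{proof}

\end{document}
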